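# Real elliptic surfaces are not quasi-simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct real elliptic surfaces that are deformation equivalent over ℂ and equivariantly diffeomorphic, even equivariantly symplectomorphic, but not deformation equivalent over ℝ. This answers a question of Kharlamov–Kulikov and Degtyarev–Itenberg–Kharlamov. The examples include simply connected surfaces, with exponentially many real deformation classes in one equivariant diffeomorphism type. Examples occur in all but finitely many complex deformation classes of relatively minimal elliptic surfaces with positive Euler number and no multiple fibres.

## 1. Introduction

A *real surface* is a compact complex surface $X$ with an antiholomorphic involution $\sigma$, whose fixed set is denoted $X_{\mathbb R}$. A *real deformation* is a proper holomorphic submersion onto a disc, with an antiholomorphic involution covering complex conjugation. Its fibres over real points are declared equivalent. Together with isomorphisms, this generates *real deformation equivalence*.

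A complex deformation class is *quasi-simple* if any two equivariantly diffeomorphic real surfaces in it are real deformation equivalent. Deciding this is the real "Dif = Def" problem.

**Previous results.** Frediani [F] proved quasi-simplicity for primary Kodaira surfaces, and Catanese and Frediani [CF] proved it for hyperelliptic surfaces. It also holds for rational surfaces (Degtyarev–Kharlamov), geometrically ruled surfaces (Welschinger), abelian surfaces (Comessatti), K3 surfaces (Nikulin) and Enriques surfaces (Degtyarev–Itenberg–Kharlamov). References are in the introduction of [KK]. Kharlamov and Kulikov [KK] found counterexamples among Campedelli surfaces, which are of general type and have fundamental group $(\mathbb Z/2)^3$.

The question for elliptic surfaces is posed in [KK] and in [DIK], where they are called "essentially the last special class of surfaces" for which it is open. The papers [DIK, DIZ] classify the maximal, submaximal and type I cases under deformations in which singular fibres do not collide. Degtyarev and Salepci [DS] proved that the closely related trigonal M-curves on Hirzebruch surfaces are quasi-simple.

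**New results.** For $n\ge1$, let $E(n,g)$ be the class of relatively minimal elliptic surfaces without multiple fibres, with base of genus $g$ and Euler number $12n$. It is a single complex deformation class (Kas, Seiler; see [FM, Ch. I]). Its members have Kodaira dimension 1 if $n+2g>2$, and they are simply connected if $g=0$.

**Theorem.** *Assume one of the following:*

* **(A)** $g\ge0$, $k\ge1$, $n\ge 33k+4$, *and* $M=2^k$;
* **(B)** $g\ge2$, $n\ge1$, *and* $M=\max\{2,\tfrac12\binom{g}{\lfloor g/2\rfloor}\}$.

*Then $E(n,g)$ contains at least $M$ real projective surfaces, each with a real section, such that any two of them*

1. *are related by an equivariant diffeomorphism preserving the orientations and the elliptic fibrations;*
2. *are equivariantly symplectomorphic, for suitable anti-invariant Kähler forms;*
3. *are not real deformation equivalent.*

In (3) all real deformations are allowed. Singular fibres may collide and the section may disappear.

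**Corollary.** *The class $E(n,g)$ is not quasi-simple, except possibly when $g\le1$ and $n\le36$. In particular, quasi-simplicity fails for simply connected surfaces.*

To my knowledge these are the first counterexamples not of general type, and the first simply connected ones. I do not settle the remaining small classes, or those with multiple fibres or Euler number zero.

**Method.** We construct a surface by prescribing its period map on one half of the base. The smooth type depends only on the boundary values of this map. The deformation type also remembers which boundary arcs are connected within the preimages of certain regions.

The example behind (A) is modelled on Milnor's plane curve that bounds two different immersed discs (see [P]). Our use of period maps is a version of the real dessins of Orevkov [O] and [DIK]. The circles inserted in (B) correspond to the hyperbolic components of [DIK].

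## 2. Reduction to generic paths

A *datum* $w=(B,L,p,q)$ consists of a compact curve $B$, a line bundle $L$ of degree $n$, and sections $p\in H^0(L^4)$, $q\in H^0(L^6)$. We require the Weierstrass surface
$$W:\quad y^2=x^3+px+q$$
to have only rational double points. Put $D=4p^3+27q^2$ and $j=4p^3/D$. The minimal resolution $X(w)$ is a relatively minimal elliptic surface with a section. Real data correspond to real surfaces with a real section.

Call $w$ *smooth* if $W$ is smooth. Each singular fibre is then nodal (a simple zero of $D$) or cuspidal ($p=q=0$, $q'\neq0$).

A *generic path* is a path of smooth real data whose singular fibres are all nodal, except at finitely many *exceptional times*. At such a time there is exactly one cuspidal fibre. It is real, and it splits into two real nodal fibres on one side and two conjugate ones on the other.

**Proposition 2.1.** *Let $w,w'$ be real data with only nodal singular fibres. Suppose that $X(w)$ has Kodaira dimension 1 and that $X(w)_{\mathbb R}$ has a spherical component. If $X(w)$ and $X(w')$ are real deformation equivalent, then a generic path joins $w$ to a datum isomorphic to $w'$.*

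*Proof.* In Kodaira dimension 1 the elliptic fibration is unique. Every deformation of the surface is a deformation of the fibration, and it preserves relative minimality and the absence of multiple fibres ([FM, §I.7], [DIK, §3.1]).

*Step 1: we may keep a real section.* Every surface $f:X\to B$ in the real deformation class has the following property: each circle of $B_{\mathbb R}$ is covered with degree one by a loop in $X_{\mathbb R}$. We claim that every real fibre contains a real point at which $f$ is a submersion.

Let $t$ be a real coordinate centred at $b\in B_{\mathbb R}$. Then $t\circ f$ changes sign near some point of $X_{\mathbb R}$ over $b$. Otherwise $f|_{X_{\mathbb R}}$ would lift to $B_{\mathbb R}$ cut open at $b$, contradicting the property above. Hence the fibre has an invariant component of odd multiplicity with infinitely many real points.

If this multiplicity is 1, the claim follows. Otherwise the fibre has type $II^*$, $III^*$ or $IV^*$. In each of these diagrams, an involution fixing a component of odd multiplicity also fixes an end component of multiplicity 1. That component meets its unique neighbour in a real point, so it has a circle of real points. This proves the claim.

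Consequently, a small real deformation of $X$ has a local section near each singular fibre. We can choose these sections real at real fibres and conjugate at conjugate fibres. They identify the smooth fibres nearby with their Jacobians. Glue these neighbourhoods to the relative Jacobian of the smooth part. This shows that the Jacobian surfaces form a real deformation with a real section.

The original surfaces are their own Jacobians. So we may assume that all deformations have a real section. Each is then a simultaneous resolution of a real family of Weierstrass surfaces.

*Step 2: $j$ is never constant.* Suppose it is. Then every singular fibre is a cuspidal curve, a union of rational curves through one point, or a tree of rational curves. Its component meeting the section is invariant and has real points, so its real locus is connected.

A spherical component of $X_{\mathbb R}$ cannot submerse onto a circle. It therefore meets a singular fibre, and hence contains a real circle of the section. That circle maps with degree one to a circle of $B_{\mathbb R}$. This is impossible for a loop in a sphere.

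*Step 3: versality.* Deformations of $w$ are governed by the complex $\mathcal A_L\to L^4\oplus L^6$, where $\mathcal A_L$ is the rank two sheaf of first order differential operators on $L$. Locally its image is spanned by $(p',q')$ and $(4p,6q)$. Since $j$ is nonconstant, the map is injective with torsion cokernel $\mathcal N$.

Thus there are no infinitesimal automorphisms and no obstructions. So $w$ has a smooth universal deformation $U$, defined over $\mathbb R$, with tangent space $H^0(\mathcal N)$.

Put $F=x^3+px+q$. At a singular point of $W$, the space $T^1=\mathcal O/(F,F_x,F_t)$ is generated by $1$ and $x$ over $\mathcal O_B$. The map $(a,b)\mapsto ax+b$ sends the two vectors above to $F_t$ and $6F-2xF_x$. Each fibre has at most one singular point, so $H^0(\mathcal N)\to\bigoplus T^1$ is surjective. Hence $U$ is versal for the singularities of $W$.

*Step 4: removing the singularities.* We use the theorem of Brieskorn and Artin [Br, A]. The functor of simultaneous minimal resolutions is represented by an algebraic space $R\to U$, here defined over $\mathbb R$. When $U$ is versal, the germ of $R$ at $X(w)$ is the pullback of $\mathfrak h\to\mathfrak h/G$ by a submersion $U\to\mathfrak h/G$. Here $G$ is the product of the Weyl groups of the singularities, and $\mathfrak h$ is its reflection representation.

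This germ is therefore smooth. Singular Weierstrass surfaces occur along the pullbacks of the root hyperplanes, which we call walls. Intersections of two walls have real codimension at least two in $R_{\mathbb R}$. Hence any two points of the germ $R_{\mathbb R}$ off the walls are joined by a path crossing one wall at a time.

At such a crossing, $R_{\mathbb R}\to U_{\mathbb R}$ is a fold $(z_1,z')\mapsto(\pm z_1^2,z')$. The two sides of the wall have the same image. So all points of the germ off the walls give data in a single path component of the space of smooth real data.

A real deformation with a section gives a path in $R_{\mathbb R}$, so this component is constant along it. For a smooth datum it is the component of the datum itself. Thus $w$ and $w'$ are joined by a path of smooth real data.

*Step 5: general position.* At a cuspidal fibre, let $\lambda$ be the value of $p$ at the nearby zero of $q$, regarded as a function on $U$. Its differential is $(a,b)\mapsto a-(p'/q')b$, evaluated at that fibre. These differentials are independent for distinct cuspidal fibres.

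We can therefore perturb the path to cross one hypersurface $\lambda=0$ at a time, transversally. The cuspidal fibre at a crossing is unique, hence real. The two nearby zeros of $D$ are real for $\lambda<0$ and conjugate for $\lambda>0$. ∎

## 3. Surfaces from period maps

### Tiles, corners and sides

Regard the upper half-plane $\mathbb H$ as the space of positively oriented linear complex structures on $\mathbb R^2/\mathbb Z^2$. Its cusps are the primitive vectors of $\mathbb Z^2$ up to sign.

The reflections in $PGL_2(\mathbb Z)$ have two kinds of *mirrors*. The *Farey geodesics* join cusps of determinant $\pm1$ and cut $\mathbb H$ into ideal *Farey triangles*. The *medians* join cusps of determinant $\pm2$. Each median perpendicularly bisects a unique Farey geodesic and joins the opposite vertices of the two adjacent triangles.

The mirrors cut each Farey triangle into six *tiles*. A tile has area $\pi/6$ and exactly one cusp.

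Let $w$ be a smooth real datum such that $B_{\mathbb R}$ divides $B$. Let $S$ be a closed half of $B$, and put $S^\circ=S\setminus\{D=0\}$. The multivalued period map $\tau:S^\circ\to\mathbb H$ has the following standard properties.

* **(P1)** On each component $I$ of $\partial S^\circ$, the real structure acts on $H_1$ of the fibre by a reflection $c_I$, and $\tau(I)$ lies in its mirror. This mirror is a Farey geodesic if $D<0$ on $I$, and a median if $D>0$.
* **(P2)** Call a real simple zero of $D$ a *corner*. A branch of $\tau$ maps a neighbourhood of a corner in $S^\circ$ conformally onto a neighbourhood of the cusp in one tile, the *tile of the corner*. That cusp is the vanishing cycle.

An interval between consecutive corners is a *side* if $\tau$ runs from one end of its mirror to the other, not necessarily monotonically. The tiles of its two corners then lie to the left of the oriented mirror. A *zigzag* is a side on a Farey geodesic.

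### The construction

Conversely, let $S$ be a compact planar Riemann surface with $g+1$ boundary circles. Let $12n$ corners be marked on one of them, the *main circle*, and let $S^\circ$ be their complement. Suppose that $\tau:S^\circ\to\mathbb H$ is holomorphic, satisfies (P2), and maps each component of $\partial S^\circ$ into a mirror. Assume that the number of sides is even.

For each component $I$, choose one of the two matrices $c_I\in GL_2(\mathbb Z)$ inducing the reflection in its mirror. We require the two matrices at each corner to have the same eigenvalue on the cusp of that corner. Along an interval, this eigenvalue changes sign exactly when the interval is a side. So there are two consistent choices on each circle.

Let $B=S\cup\bar S$ be the double. Glue the trivial $\mathbb R^2/\mathbb Z^2$-bundles over $S^\circ$ and $\bar S^\circ$ by the matrices $c_I$, and let $\sigma$ exchange the halves. By Schwarz reflection, $\tau$ makes this flat bundle a real holomorphic family of elliptic curves.

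At a corner the monodromy is a primitive unipotent matrix, and by (P2) the family extends with a nodal fibre. We obtain a real surface in $E(n,g)$ with a real section.

Suppose that an interval on a Farey geodesic returns to its initial cusp, and that $c_I$ fixes this cusp vector. Then one real circle of the fibre shrinks to a point at both ends of the interval. It sweeps out a spherical component of $X_{\mathbb R}$. All our examples have such an interval, and we always choose the sign on the main circle to produce a sphere.

**Lemma 3.1.** *Suppose that two sets of such data are related by an orientation preserving diffeomorphism $h:S\to S'$ matching the corners, their tiles, and the matrices $c_I$. Then the resulting surfaces satisfy assertions (1) and (2) of the Theorem.*

The first assertion is in the spirit of Salepci's classification of totally real Lefschetz fibrations [S].

*Proof.* By (P2), we can isotope $h$ so that $\tau'\circ h=\tau$ near the corners and its double is smooth. Then $h\times\mathrm{id}$ is an equivariant isomorphism of the flat torus bundles. It is holomorphic over punctured neighbourhoods of the corners, so it extends over the nodal fibres by uniqueness of relatively minimal models. This gives the diffeomorphism $H$ in (1). It preserves the zero section $O$.

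For (2) we use Thurston's argument. The class $[O]+m[\text{fibre}]$ is ample for large $m$. Choose anti-invariant Kähler forms $\omega,\omega'$ in these classes, and anti-invariant area forms $\eta,\eta'$ of area 1 on the bases. For $0\le u\le 1$ put
$$\omega_u=(1-u)\omega+uH^*\omega',\qquad \eta_u=(1-u)\eta+uh^*\eta'.$$
The form $\omega_u$ is positive on the fibres and Kähler near the singular fibres. Hence, for large $K$ and all $u$,
$$(\omega_u+Kf^*\eta_u)^2=\omega_u^2+2K\,\omega_u\wedge f^*\eta_u>0.$$
These symplectic forms are cohomologous and anti-invariant. The endpoints are Kähler forms on the two surfaces. The equivariant Moser theorem gives (2). ∎

### Slit polygons

Let $P\subset\mathbb H$ be an ideal polygon of area $a\pi$ bounded by mirrors. At each vertex, slit $P$ along an initial ray of every mirror entering its interior, keeping the slits disjoint. Regard the two banks of each slit as distinct boundary arcs, and add one point at each end of the resulting surface.

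This gives a disc with a tautological map $\tau$ satisfying (P2). It has one corner for each of the $6a$ tiles of $P$, and it has $a+2$ sides. Cutting a further compact slit along a mirror adds a boundary circle without corners.

## 4. Following the period map along a path

Along a generic path, nodal fibres may enter the interior of $S$, and $\tau$ becomes multivalued. We control this with a subgroup of the modular group.

Let $\Gamma\subset PSL_2(\mathbb Z)$ be torsion free, and put $\Sigma=\Gamma\backslash\mathbb H$. A cusp is *small* if $\Gamma$ contains its full stabilizer. A *cap* is a Farey triangle with a small vertex. A corner is *essential* if its tile is not in a cap.

A *$\Gamma$-structure* on $S$ is a map $\varphi:S^\circ\to\Sigma$ that locally lifts to a period map and satisfies:

> **(Z)** For every zigzag, the Farey triangle containing the tiles of its two corners has a small cusp as its vertex opposite the zigzag.

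When a $\Gamma$-structure is given, tiles and mirrors are taken modulo $\Gamma$.

**Lemma 4.1.** *Along a generic path, a $\Gamma$-structure extends to a continuous family of maps $\varphi_s:S_s^\circ\to\Sigma$, which are $\Gamma$-structures at all nonexceptional times. The tiles of corners and the mirrors of intervals are constant, with one exception. At an exceptional time a zigzag with two inessential corners appears or disappears, in an interval whose mirror is contained in the union of the caps.*

*Proof.* Between exceptional times the fibration is topologically constant, and the assertion is clear.

At an exceptional time, take a small half-disc $\Delta\subset S$ centred at the point under the cuspidal fibre. Outside $\Delta$ the map $\varphi_s$ continues through this time. Lift it to a branch of $\tau$ along the semicircle of $\partial\Delta$. At the endpoints $t_\pm$ of the semicircle we have $D>0$. So $\tau(t_\pm)$ lie on medians $\mu_\pm$ independent of $s$.

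Recall that the two vanishing cycles of a perturbed cuspidal fibre have intersection number $\pm1$.

When the two zeros of $D$ are real, they therefore bound a zigzag, say from $a$ to $b$. Let $(a,b,z)$ be the Farey triangle on its left. By (P2), $\mu_-$ and $\mu_+$ are the medians of this triangle issuing from $a$ and $b$. They bisect $(b,z)$ and $(a,z)$, whose only common endpoint is $z$.

When the zeros are conjugate, let $z'$ be the vanishing cycle of the one in $\Delta$. The real structure at $t_\pm$ sends $z'$ to the vanishing cycle of the conjugate zero, along the conjugate path. This cycle meets $z'$ once. So both $\mu_-$ and $\mu_+$ bisect Farey geodesics ending at $z'$. Hence $z'=z$.

If the path passes from real to conjugate zeros, then $z$ is small by (Z). The new monodromy lies in $\Gamma$, so $\varphi_s$ extends over the punctured half-disc. In the other direction, the existence of $\varphi_s$ shows that $z'$ is small. The map then extends over the simply connected set $\Delta\cap S^\circ$, and the new zigzag satisfies (Z).

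In both cases, the two corner tiles and the medians $\mu_\pm$ lie in Farey triangles with vertex $z$. Continuity at the exceptional time follows by shrinking $\Delta$. ∎

Say that $x\in\partial S$ is *adjacent* to an open set $\Omega\subset\operatorname{int}S^\circ$ if $\Omega$ contains all interior points sufficiently near $x$.

**Lemma 4.2.** *Let $T$ be a tile whose cusp is not small, and let $V\subset\Sigma$ be an open set containing $\operatorname{int}T$. Let $\Omega$ be a union of components of $\varphi_s^{-1}(V)\cap\operatorname{int}S^\circ$. At every time $s$, the degree of $\varphi_s|_\Omega$ over $\operatorname{int}T$ equals the number of corners with tile $T$ adjacent to $\Omega$.*

*Proof.* The boundary maps to mirrors. At a zero of $D$, the map $\varphi_s$ tends to a cusp or, for a cuspidal fibre, to a vertex of the tiling. So the map is proper over $\operatorname{int}T$, and its degree can be computed near the cusp of $T$.

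Interior nodal fibres map to small cusps and contribute nothing. By (P2), each corner with tile $T$ adjacent to $\Omega$ contributes one. ∎

## 5. Proof of case (A)

### The group

Let $Q$ be the ideal hexagon with vertices
$$\infty,\ -1,\ -\tfrac12,\ 0,\ \tfrac12,\ 1.$$
It consists of four Farey triangles with common vertex $0$. The Farey triangles just outside its six edges have outer vertices
$$-2,\ -\tfrac23,\ -\tfrac13,\ \tfrac13,\ \tfrac23,\ 2.$$
Let $\Gamma$ be generated by the stabilizers of these six cusps.

By Poincaré's polygon theorem, $\Gamma$ is torsion free of index 30. The surface $\Sigma$ consists of $Q$ and the six outer triangles, each with its two outer edges glued together. These six triangles are exactly the caps, since the one remaining cusp of $\Sigma$ has width 24.

The medians $\ell_\pm=\{\operatorname{Re}\tau=\pm\frac12\}$ lie in $Q$ and cut $\Sigma$ into three open regions. Let $\Lambda_-$ be the region to the left of $\ell_-$, and $\Lambda_+$ the region to the right of $\ell_+$. They are disjoint, and each consists of six tiles of $Q$ and two caps.

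### Four pieces

Write a counterclockwise edge of $Q$ as $u\to v$, choosing the primitive vectors so that $u+v$ is its outer vertex. Its *ear* is the ideal triangle $(u,2u+v,v)$. The ear is contained in the two caps $(u,u+v,v)$ and $(u,2u+v,u+v)$.

The edge $2u+v\to v$ of the ear is a median. Its edge $u\to2u+v$ is a Farey geodesic, with the small cusp $u+v$ opposite it on the left.

Define $\alpha,\beta,\gamma,\delta$ by taking the following parts of $Q$ and attaching an ear to each edge of $Q$ that they contain.

| piece | range of $\operatorname{Re}\tau$ in $Q$ | area with ears | long slit |
|---|---|---|---|
| $\alpha$ | $[-1,-\frac12]$ | $3\pi$ | from $-1$ to $\operatorname{Re}\tau=-0.6$ |
| $\beta$ | $[-1,\frac12]$ | $7\pi$ | from $-1$ to $\operatorname{Re}\tau=0.4$ |
| $\gamma$ | $[-\frac12,1]$ | $7\pi$ | from $1$ to $\operatorname{Re}\tau=-0.4$ |
| $\delta$ | $[\frac12,1]$ | $3\pi$ | from $1$ to $\operatorname{Re}\tau=0.6$ |

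Make each into a slit polygon. The *long slit* runs along the median $d=\{|\tau|=1\}$ as indicated, and the other slits stay close to their cusps.

The only zigzags are the free Farey edges of the ears, so (Z) holds. The images of $\alpha,\beta$ in $\Sigma$ avoid $\Lambda_+$, and those of $\gamma,\delta$ avoid $\Lambda_-$.

The oriented boundary leaves the cusp along the *outgoing* bank of the long slit and comes back along the *returning* bank. The outgoing bank is the upper one for $\alpha,\beta$ and the lower one for $\gamma,\delta$.

To *sew at $x$* an upper bank of one piece to a lower bank of another, identify their copies of a short segment of $d$ around $\operatorname{Re}\tau=x$. This is a boundary connected sum. The map $\tau$ is holomorphic across the segment, and each endpoint of the segment looks like the tip of a slit.

### The examples

A plane tree with $N$ edges has $2N$ angles at its vertices, met in cyclic order by walking around the tree. Colour the vertices alternately *left* and *right*, and mark one angle at each vertex. Record marked angles by $\mathsf L,\mathsf R$ and unmarked ones by $\mathsf l,\mathsf r$, according to colour.

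The word $\mathsf{L\,r\,L\,R\,l\,R}$ comes from two different trees. Both are paths with three edges. Their successive vertices carry the angles
$$\{1\},\{2,6\},\{3,5\},\{4\}\qquad\text{or}\qquad\{3\},\{2,4\},\{1,5\},\{6\}.$$

Take $k$ such trees, each of either kind. Join them in order at their angles numbered 1, forming a common *root* vertex. Of the $k$ angles between consecutive trees, mark only the first. We obtain $2^k$ trees $\Theta$ with $N=3k$ edges and the same word
$$\mathsf L\,\mathsf u\,(\mathsf l\,\mathsf u)^{k-1},\qquad \mathsf u=\mathsf{r\,L\,R\,l\,R}.$$
The partitions of the letters by vertices are pairwise different. The root has valence at most $2k$, and all other vertices have valence at most 2.

Choose integers $a,b\ge0$ with
$$7a+3b=2n-65k+3.$$
This is possible because the right side is at least 12. At each vertex, number the edges $e_1,e_2,\dots$ starting from the marked angle. Build a disc $S_\Theta$ as follows.

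1. For each left vertex take a *chain* of copies of $\beta$: $2k$ at the root and two elsewhere. Append $a$ more copies of $\beta$ and $b$ copies of $\alpha$ to the root's chain. In each chain, sew the returning bank of each piece to the outgoing bank of the next, at $-0.9$.
2. For the unmarked angle between $e_i$ and $e_{i+1}$, take a new copy of $\alpha$. Sew its outgoing bank to the returning bank of the $i$-th piece of the chain, at $-0.7$.
3. Treat right vertices in the same way, using chains of two copies of $\gamma$, copies of $\delta$, and the positions $0.9$ and $0.7$.
4. If an edge is $e_i$ at its left end and $e_{i'}$ at its right end, sew the outgoing banks of the $i$-th and $i'$-th pieces of the two chains, at $0$.

The total area is
$$\bigl(7\cdot 8k+3(3k-1)+7a+3b\bigr)\pi=2n\pi,$$
so there are $12n$ corners.

In a chain, one boundary interval runs out and back along the long slits of its successive pieces. It meets the sewing places of $e_1$, the first unmarked angle, $e_2$, and so on, in this order. The complementary arc contains all the corners of the chain.

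Hence $\partial S_\Theta$ follows the walk around $\Theta$. Its corners form $2N$ consecutive *blocks*, one for each letter. A capital letter gives a *major* block, consisting of the corners of a chain. A lower case letter gives a *minor* block, consisting of the corners of one $\alpha$ or $\delta$. Consecutive blocks are separated by a side on $d$.

In particular, **the cyclic sequence of corner tiles in $\mathbb H$ does not depend on $\Theta$.** The number of sides is $2n+2N$ plus twice the number of pieces, so it is even.

If $g>0$, cut $g$ additional compact slits along the imaginary axis in one copy of $\beta$. Choose the same matrices $c_I$ for all $\Theta$. Section 3 gives $2^k$ surfaces $X_\Theta\in E(n,g)$, each with a $\Gamma$-structure $\varphi_\Theta$. By Lemma 3.1 they satisfy (1) and (2).

### The invariant

Transport $\varphi_\Theta$ along a generic path. By Lemma 4.1, the essential corners persist, with their tiles and cyclic order. So do the sides on $\ell_\pm$, since these mirrors are not in caps. The blocks therefore persist. The *arc* of a block is the closed boundary arc from its first to its last essential corner.

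Call two left blocks *linked* if their arcs contain points adjacent to the same component of $\varphi^{-1}(\Lambda_-)\cap\operatorname{int}S^\circ$. Define linking of right blocks in the same way, using $\Lambda_+$. Let $\Pi$ be the partition of the $2N$ blocks generated by linking. It is defined at all times, including exceptional ones.

**Lemma 5.1.** *Every class of $\Pi$ contains a major block.*

*Proof.* Suppose that a class consists of $r$ minor blocks. Assume they are left blocks; the other case is the same.

Let $\Omega$ be the union of the components of $\varphi^{-1}(\Lambda_-)\cap\operatorname{int}S^\circ$ adjacent to points of their arcs. Let $T$ be any of the six tiles of $Q$ in $\Lambda_-$. Each of the $r$ blocks has exactly one corner with tile $T$. Any other corner with tile $T$ belongs to a left block outside the class, so it is not adjacent to $\Omega$. By Lemma 4.2, $\Omega$ has degree $r$ over $T$.

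The set $\Omega$ is nonempty. It is not all of the connected set $\operatorname{int}S^\circ$, because some points map to $\Lambda_+$. Hence it has a boundary point $z$ in $\operatorname{int}S^\circ$, and $\varphi(z)\in\ell_-$.

Near $z$, the set $\Omega$ contains a sector whose edges map to $\ell_-$. Moving $z$ along such an edge, we may assume that $y=\varphi(z)$ is neither a critical value nor a vertex of the tiling. Let $T$ be the tile in $\Lambda_-$ bordering $y$.

Each of the $r$ blocks contains a side running along all of $\ell_-$, from $-\frac12$ up to $\infty$. This side passes through $y$ upwards at least once. Such a boundary point is adjacent to $\Omega$, because $\varphi$ preserves orientation.

These $r$ points and $z$ are distinct. So points of $\operatorname{int}T$ near $y$ have at least $r+1$ preimages in $\Omega$, a contradiction. ∎

**Lemma 5.2.** *The partition $\Pi$ has exactly $N+1$ classes.*

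*Proof.* There are $N+1$ major blocks, one for each vertex of $\Theta$. By Lemma 5.1, the number $\nu$ of classes is at most $N+1$.

For each class, take the union of its arcs and of paths realizing its links. These connected sets are pairwise disjoint. For classes of the same colour this follows from the definition, and for opposite colours it follows from $\Lambda_-\cap\Lambda_+=\emptyset$. Since $S$ is planar, no two classes interlace on the main circle.

Represent the blocks by $2N$ points on a round circle. The convex hulls of the classes are then disjoint, and they cut the disc into $2N-\nu+1$ regions. Neighbouring blocks have different colours, so they lie in different classes. Each region therefore contains at least two of the $2N$ gaps between neighbours.

Thus $2N-\nu+1\le N$, that is, $\nu\ge N+1$. ∎

**Lemma 5.3.** *The partition $\Pi$ is constant along the path, and it equals the partition by vertices of $\Theta$.*

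*Proof.* Realize a link by a path between two boundary points, with interior in $\varphi^{-1}(\Lambda_\pm)\cap\operatorname{int}S^\circ$. Move its endpoints slightly along their arcs so that they are regular points of $\varphi$ in $S^\circ$, not lying over vertices of the tiling.

Each endpoint either maps into $\Lambda_\pm$, or lies in an interval with mirror $\ell_\pm$ and has a half-neighbourhood whose interior maps into $\Lambda_\pm$. Both conditions persist at nearby times. The rest of the path stays in $\varphi^{-1}(\Lambda_\pm)$ by compactness.

So the partition at nearby times is equal or coarser. By Lemma 5.2 it is equal. Hence $\Pi$ is constant.

In $S_\Theta$ itself, $\varphi^{-1}(\Lambda_-)$ lies in the copies of $\alpha$ and $\beta$. Copies belonging to different vertices are disjoint. So linked left blocks belong to the same vertex, and likewise for right blocks. Thus $\Pi$ refines the vertex partition. Both have $N+1$ classes, so they coincide. ∎

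### Conclusion

Suppose that $X_\Theta$ and $X_{\Theta'}$ are real deformation equivalent. By Proposition 2.1 and Lemma 4.1, $\varphi_\Theta$ is transported to a $\Gamma$-structure $\varphi'$ on one half of the base of $X_{\Theta'}$. We claim that it is $\varphi_{\Theta'}$.

Identify that half with $S_{\Theta'}$, using complex conjugation if necessary. Then $\varphi'$ is the projection of $A\circ\tau_{\Theta'}$ for some $A\in PGL_2(\mathbb Z)$. The element $A$ reverses orientation exactly when the halves were exchanged.

All six ears occur in $S_{\Theta'}$. By (Z), $A$ sends the six outer vertices to small cusps. Hence $A\Gamma A^{-1}\subset\Gamma$, and equality holds because the index is finite.

So $A$ induces an isometry of $\Sigma$ preserving the caps, and hence preserving $Q$ with its triangulation. It is therefore the identity or the reflection induced by $\tau\mapsto-\bar\tau$.

The reflection exchanges $\Lambda_-$ and $\Lambda_+$. But both $\varphi'$ and $\varphi_{\Theta'}$ have $6(6k-1+a+b)$ essential corners over $\Lambda_-$ and $30k$ over $\Lambda_+$. These numbers differ, since $a+b>0$. This proves the claim.

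The blocks can be read from the sequence of essential tiles: a new block begins exactly where the cusp, as a vertex of $Q$, jumps between $-1$ and $1$. The path therefore matches the blocks of $\Theta$ with those of $\Theta'$, preserving their cyclic order.

The root's major block is the only one with more than 36 essential corners. So the matching is the identity on the letters of the word. By Lemma 5.3 the two vertex partitions agree, and $\Theta=\Theta'$. This proves case (A). ∎

## 6. Proof of case (B)

### The examples

Let $P$ be the slit polygon with vertices
$$\infty,\ -1,\ 1,\ 3,\ \dots,\ 4n-1.$$
It has area $2n\pi$ and $2n+2$ sides. Its two vertical sides are zigzags, with opposite vertices $0$ and $m=4n-2$. The other sides lie on medians.

Cut $g$ further disjoint compact slits along the Farey geodesic $e=\{\operatorname{Re}\tau=1\}$. On each new boundary circle, the matrix $c_I$ has eigenvalue $+1$ at one end of $e$, and we may choose either end. Record the choice by an arrow pointing to that end.

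Fix the signs on the main circle. Each sequence of $g$ arrows along $e$ then gives a real surface in $E(n,g)$.

Any permutation of the $g$ new circles is realized by an orientation preserving diffeomorphism fixing the main circle. By Lemma 3.1, sequences with the same number of upward arrows give surfaces satisfying (1) and (2). We show that the real deformation class determines the sequence, up to reversing the line $e$.

### The order of the circles is invariant

Let $\Gamma$ be generated by the stabilizers of $0$ and $m$. Their generators pair the geodesics $(\infty,0),(0,1)$ and $(m-1,m),(m,\infty)$. By the ping-pong lemma, $\Gamma$ is free, and the open region bounded by these four geodesics embeds in $\Sigma$.

This region contains the Farey triangles $(\infty,0,1)$ and $(\infty,1,2)$, so the cusps $1$ and $\infty$ are not small. The period map of each of our surfaces gives a $\Gamma$-structure.

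Let $T$ be either of the two tiles of $(\infty,1,2)$ bordering $e$. We claim:

> $(*)$ Exactly one corner with tile $T$ is not an end of a zigzag.

The parts of $P$ outside the embedded region lie in $(\infty,-1,0)$ and $(\infty,m,m+1)$. These triangles are equivalent to $(\infty,0,1)$ and $(\infty,m-1,m)$. So another tile of $P$ is equivalent to $T$ only when $n=1$, and then it belongs to an end of the zigzag $3\to\infty$. Thus $(*)$ holds initially. By Lemma 4.1 it holds along any generic path.

The $g$ extra circles have $D<0$, so no exceptional event occurs on them. They continue to map to $e$, which embeds in $\Sigma$, and their arrows are constant. Their images are segments of positive length, since $\varphi$ is nonconstant.

Take a generic point $y\in e$, and let $T$ be the tile of $(\infty,1,2)$ bordering it. Suppose that $r$ zigzags have a corner with tile $T$. By $(*)$ and Lemma 4.2, the degree of $\varphi$ over $T$ is $r+1$.

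Each of these zigzags passes through $y$ with $T$ on its left, and so accounts for one sheet over $T$ near $y$. An extra circle whose image contains $y$ passes through it in both directions, so it also accounts for a sheet. Hence at most one extra circle passes through $y$.

The $g$ segments therefore have disjoint interiors at all times. Their order along $e$ cannot change.

### Conclusion

Suppose that two of our surfaces are real deformation equivalent. Join them by a generic path, using Proposition 2.1. As in Section 5, the transported structure is the projection of $A\circ\tau'$, where $\tau'$ is the period map of the second surface and $A\in PGL_2(\mathbb Z)$.

The element $A$ maps $e$ isometrically onto a $\Gamma$-translate of $e$, carrying the slits and their arrows with it. So the two sequences agree up to reversing $e$.

The sequences with $\lfloor g/2\rfloor$ upward arrows thus give at least $\frac12\binom g{\lfloor g/2\rfloor}$ real deformation classes. This is more than one when $g\ge3$.

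For $g=2$, the two arrows point either towards each other or away from each other. Reversing $e$ preserves each pattern, so there are two classes. This proves case (B). ∎

## References

[A] M. Artin, *Algebraic construction of Brieskorn's resolutions*, J. Algebra 29 (1974), 330–348.

[Br] E. Brieskorn, *Singular elements of semi-simple algebraic groups*, Actes du Congrès International des Mathématiciens (Nice, 1970), vol. 2, 279–284.

[CF] F. Catanese, P. Frediani, *Real hyperelliptic surfaces and the orbifold fundamental group*, J. Inst. Math. Jussieu 2 (2003); arXiv:math/0012003.

[DIK] A. Degtyarev, I. Itenberg, V. Kharlamov, *On deformation types of real elliptic surfaces*, Amer. J. Math. 130 (2008), 1561–1627.

[DIZ] A. Degtyarev, I. Itenberg, V. Zvonilov, *Real trigonal curves and real elliptic surfaces of type I*, arXiv:1102.3414.

[DS] A. Degtyarev, N. Salepci, *Products of pairs of Dehn twists and maximal real Lefschetz fibrations*, arXiv:1110.4093.

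[F] P. Frediani, *Real Kodaira surfaces*, arXiv:math/0404390.

[FM] R. Friedman, J. Morgan, *Smooth Four-Manifolds and Complex Surfaces*, Springer, 1994.

[KK] V. Kharlamov, Vik. Kulikov, *Surfaces with DIF≠DEF real structures*, Izv. Math. 70 (2006), 769–807.

[O] S. Orevkov, *Riemann existence theorem and construction of real algebraic curves*, Ann. Fac. Sci. Toulouse Math. (6) 12 (2003), 517–531.

[P] V. Poénaru, *Extension des immersions en codimension 1 (d'après Samuel Blank)*, Séminaire Bourbaki, exposé 342 (1968).

[S] N. Salepci, *Invariants of totally real Lefschetz fibrations*, Pacific J. Math. 256 (2012), no. 2; arXiv:1101.1380.
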